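# Tilted height functions with a weak tail are Gaussian at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integer-valued height functions on $\mathbb Z^2$ whose energy is a convex nearest-neighbour potential plus a quadratic tail with finite second moment. The tail may be arbitrarily weak, but must not decay faster than $|z|^{-4-\varepsilon}$. The following hold at every temperature and almost every slope.

- **Scaling limit:** the infinite-volume height function converges to a non-degenerate Gaussian free field.
- **Logarithmic delocalisation:** the variance grows logarithmically, with the constant predicted by that field.
- **Renormalisation inequality:** an effective resistance is monotone in the scale, up to summable errors.

The proof uses no expansion, integrability or reflection positivity. The model without a tail is not covered.

## 1. Introduction

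### 1.1. Preface

At slope zero, a planar height function has two phases. Lammers [Lam22] proved that they are separated by a dichotomy: either correlations decay exponentially, or the variance grows at least logarithmically. He conjectured that the scaling limit in the second case is a Gaussian free field (GFF). For the discrete Gaussian model this has now been established [OAI26].

A generic slope is expected to remove the transition altogether. The slope forces a positive density of infinite level lines, and these should make the surface Gaussian however low the temperature is (see [Vel06]). The known proofs need an exact solution or a small parameter. At intermediate temperatures neither is available, and the slope destroys the symmetries on which the zero-slope theory rests.

This article proves the prediction, at all temperatures, for a class of translation-invariant convex interactions. The class contains arbitrarily small perturbations of the discrete Gaussian, solid-on-solid and XY height functions.

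### 1.2. Definitions and main results

Let $\varepsilon>0$ be a small universal constant, fixed in the proof.

**Definition 1.1 (Interactions).** A pair $(V,J)$ is *admissible* if:

- $V:\mathbb Z\to[0,\infty)$ is convex and symmetric, with $V(a)\le C(1+a^2)$;
- $J:\mathbb Z^2\setminus\{0\}\to(0,\infty)$ satisfies $J(z)=J(-z)$,
$$\sum_z J(z)|z|^2<\infty,\qquad\text{and}\qquad \inf_z |z|^{4+\varepsilon}J(z)>0 .$$

The formal Hamiltonian is
$$\sum_{xy\text{ edge}}V(h_y-h_x)+\sum_{\{x,y\}}J(y-x)(h_y-h_x)^2.$$
Admissibility is preserved under multiplication by any inverse temperature. One may take $J(z)=\delta|z|^{-p}$ for any $\delta>0$ and $p\in(4,4+\varepsilon]$.

**Definition 1.2 (Tilted states).** Let $N$ be a power of two, $\mathbb T_N=(\mathbb Z/N)^2$, and $s\in N^{-1}\mathbb Z^2$. Consider the functions $h:\mathbb Z^2\to\mathbb Z$ for which $\varphi_x:=h_x-s\cdot x$ is $N$-periodic, and set
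$$H_N(h):=\sum_{xy\text{ edge of }\mathbb T_N}V(h_y-h_x)+\frac12\sum_{x\in\mathbb T_N}\sum_zJ(z)(\varphi_{x+z}-\varphi_x)^2 .$$
This is the energy per period minus the constant $N^2Q(s)$, where $Q(s)=\frac12\sum_z J(z)(s\cdot z)^2$.

Let $\mu_{N,s}\propto e^{-H_N}$ be the law of $h$ modulo integer constants, and write $e^{-N^2\sigma_N(s)}$ for its partition function. For $s\in\mathbb R^2$, put $s_N=\lfloor Ns\rfloor/N$. A *state of slope $s$* is a subsequential local limit of $\mu_{N,s_N}$.

A *test function* is a bounded, compactly supported function $f:\mathbb R^2\to\mathbb R$ of bounded variation with $\int f=0$. Write $\varphi_L(f):=\int f(x)\varphi_{\lfloor Lx\rfloor}\,dx$.

**Theorem 1 (GFF convergence).** *Let $(V,J)$ be admissible. For Lebesgue-almost every $s\in\mathbb R^2$ and every state $\mu$ of slope $s$, there is a positive definite matrix $\kappa$ such that, for every test function $f$,*
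$$\varphi_L(f)\ \xrightarrow[L\to\infty]{}\ \mathcal N\Big(0,\ \frac1{(2\pi)^2}\int\frac{|\hat f(k)|^2}{k\cdot\kappa k}\,dk\Big)$$
*in law under $\mu$, with convergence of the variance.*

**Theorem 2 (Logarithmic delocalisation).** *In the same setting, as $L\to\infty$ along powers of two,*
$$\frac1{L^4}\sum_{x,y\in[0,L)^2}\operatorname{Var}_\mu[h_x-h_y]=\frac{1+o(1)}{\pi\sqrt{\det\kappa}}\,\log L .$$

Some slopes must be excluded, since slope zero can be localised.

### 1.3. What is not proved

The lower bound on $J$ is used in Lemma 2.1 and Proposition 2.4, and we cannot remove it. The problem for $J=0$ therefore remains open. We do not optimise $\varepsilon$. We also do not identify $\kappa$ with the Hessian of the surface tension.

### 1.4. Developments in the field

At slope zero, Fröhlich and Spencer [FS81] proved delocalisation at high temperature. GFF convergence for the discrete Gaussian model was obtained at high temperature in [BPR24], and throughout the rough phase in [OAI26]. See [DKLM26] for the six-vertex model, and [Gar23] for long-range models at high temperature.

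At non-zero slope, Sheffield [She05] proved qualitative delocalisation at all temperatures. Logarithmic lower bounds at high temperature are due to Ott and Schweiger [OS25]. GFF limits are known for dimers [KOS06] and weakly interacting dimers [GMT17].

The closest results are those of Laslier and Lubetzky. They proved GFF convergence for the tilted solid-on-solid model at low temperature, first with an additional weak long-range potential [LL24]. They then removed that potential and also treated Ising interfaces [LL26]. Their method is an expansion around lozenge tilings. We know of no earlier GFF theorem for a non-integrable tilted lattice model that covers all temperatures.

### 1.5. A renormalisation inequality

Translating $h$ by $z$ adds $s\cdot z$ to $\varphi$. For a Diophantine slope these numbers are dense modulo one, and a short translation barely affects averages over large blocks. Block averages thus have an approximate *continuous* shift symmetry. A ferromagnetic Hamiltonian with such a symmetry is convex.

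At each scale $b$ we therefore obtain a real-valued convex model that approximates the height function. The approximation only lasts up to scale $b^{1+c}$, so infinitely many of these models must be chained together. We attach to each one a resistance matrix $\mathcal R(b)$, and prove that
$$\mathcal R(b')\preceq\mathcal R(b)+Cb^{-\varepsilon}(1+|\mathcal R(b)|)I$$
when $b'$ is slightly larger than $b$ on a polynomial scale. Hence $\mathcal R(b)$ converges. The inequality is then asymptotically saturated, and saturation forces the field to be Gaussian.

Several ideas are borrowed.

- The interplay of translations and ordering at irrational slopes comes from Aubry–Mather theory and [She05].
- Reading a Hessian as a family of conductances goes back to Helffer–Sjöstrand and Naddaf–Spencer [NS97].
- Smoothing by Gaussian noise is the mechanism of stochastic localisation and the Polchinski flow [Eld13, BBD24].
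- Our resistance is a version of the dual subadditive quantity of Armstrong and Smart [AS16].

### 1.6. Proof organisation

**Part I** derives the main results. Section 2 constructs the convex models. Section 3 states the renormalisation inequality and its three ingredients. Sections 4 and 5 prove the theorems.

**Part II** proves the ingredients (Sections 6–8) and the inequality (Section 9).

# Part I. Proof of the main results

## 2. Convex representation of height functions

### 2.1. Conventions

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, $\nabla$ for the forward gradient, and $\mathrm{KL}$ for relative entropy. Multiplicative constants may depend on $V,J,s,\varepsilon$ and on fixed test functions. Constants in exponents are universal.

A *scale* $b$ is a large power of two. The symbol $\Lambda$ stands for any quantity of the form $Cb^{C\varepsilon}$. We fix universal exponents
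$$0<\varepsilon\ll a_1\ll a_2\ll a_3\ll1,$$
each a sufficiently small multiple of the next. The limit $N\to\infty$ is always taken first, along the subsequence defining $\mu$.

We use the following standard facts about a probability density proportional to $e^{-W}$ with $W''\succeq A\succ0$ [BL76, OV00].

- **Brascamp–Lieb.** The variance of $(f,\cdot)$ is at most $\mathbb E(f,(W'')^{-1}f)$. In particular, $(f,\cdot)$ is sub-Gaussian with parameter $(f,A^{-1}f)$.
- **Talagrand.** Any other law can be coupled to this one so that the difference $d$ satisfies $\mathbb E(d,Ad)\le2\,\mathrm{KL}$.
- **Marginals.** If $W(x,y)$ is convex, and strictly so in $y$, then the Hessian of $-\log\int e^{-W}dy$ in direction $w$ is at least $\mathbb E[\inf_uW''[(w,u),(w,u)]\mid x]$.

### 2.2. A priori estimates

Let $J_{xy}$ be the total coupling between $x,y\in\mathbb T_N$.

**Lemma 2.1.** *Under $\mu_{N,s}$, for any real numbers $j_{xy}$ indexed by pairs,*
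$$\log\mathbb E\exp\sum j_{xy}(\varphi_y-\varphi_x)\le\sum\big(|j_{xy}|+j_{xy}^2/J_{xy}\big).\tag{2.1}$$
*In particular, $\mathbb E(\varphi_x-\varphi_y)^4\le C|x-y|^{2\varepsilon}$, uniformly in $N$ and $s$.*

*Proof.* We use the discrete Prékopa–Leindler inequality [KL19]. It says that nonnegative functions on $\mathbb Z^n$ with
$$f_1(h)f_2(h')\le f_3\big(\lfloor\tfrac{h+h'}2\rfloor\big)\,f_4\big(\lceil\tfrac{h+h'}2\rceil\big)$$
satisfy $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

Let $a,a'$ be the increments of $h,h'$ along a pair. The increments of the two rounded midpoints have sum $a+a'$ and differ by at most one. Passing to the midpoints therefore does not increase any convex pair energy. It lowers the quadratic energy of the pair by at least $\frac12J_{xy}(|a-a'|-1)_+^2$. Moreover,
$$j(a-a')-\tfrac12J(|a-a'|-1)_+^2\le|j|+j^2/J .$$

Let $S$ be the sum in the exponent of (2.1), and fix $h_0=0$. The inequality bounds $\log(\mathbb Ee^S\,\mathbb Ee^{-S})$ by the right side of (2.1). Translation invariance gives $\mathbb ES=0$, so $\mathbb Ee^{-S}\ge1$.

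For the last claim, write $\varphi_x-\varphi_y$ as a sum of differences of averages over dyadic boxes. A difference at scale $\rho$ has $\sum|j|\le C$ and $\sum j^2/J\le C\rho^\varepsilon$. ∎

In particular, states exist at every slope.

**Lemma 2.2.** *The limit $\sigma(s)=\lim\sigma_N(s_N)$ exists, $\sigma+Q$ is convex, and $-C\le\sigma_N(s)\le C(1+|s|^2)$.*

*For every power of two $n\le N$, there is also a law on height functions of slope $s_N$ with $\mathbb E\varphi_x^4\le Cn^{2\varepsilon}$ whose energy minus entropy is at most*
$$N^2\big(\sigma_N(s_N)+C(1+|s|^2)n^{-1/2}\big).$$

*Proof.* Tile the torus with squares of side $n$. Sample from $\mu_{N,s_N}$, and add an integer on each tile so that $|\varphi|\le1$ at its corner. The entropy lost is bounded per tile. Pairs not contained in a tile have total coupling at most $Cn$ per tile. Lemma 2.1 now gives the second claim.

Alternatively, fill the tiles with independent samples of $\mu_{n,s'}$, centred in the same way. This gives
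$$\sigma_N(s)\le\sigma_n(s')+C(1+|s|^2)n^{-1/2}\qquad\text{if }|s-s'|\le10/n .$$
The limit therefore exists, and does not depend on the rounding of $s$. Taking $n=1$ gives the upper bound, and the lower bound follows by keeping only the couplings on a spanning tree. Convexity follows from the discrete Prékopa–Leindler inequality, applied to two different slopes. ∎

**Definition 2.3 (Regular slopes).** A slope $s=(s^1,s^2)$ is *regular* if, for some $c,C>0$,
$$\operatorname{dist}(ns^1,\mathbb Z)\ge cn^{-3/2}\quad\forall n\ge1,\qquad\sigma(s+\lambda)+\sigma(s-\lambda)\le2\sigma(s)+C|\lambda|^2\quad\forall\lambda\in\mathbb R^2 .$$

Almost every slope is regular, by Borel–Cantelli and Alexandrov's theorem. **From now on, $s$ is regular.**

### 2.3. The convex model at scale $b$

Put $M=N/b$ and $\eta=c_0b^{-\varepsilon}$, with $c_0>0$ small. Let $\psi(x)=(1-|x^1|)_+(1-|x^2|)_+$ and $\mathsf S=(1-\Delta)^{-1}$. Define three fields on $\mathbb T_M$:
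$$X_i=\sqrt\eta\,b^{-2}\sum_x\psi(x/b-i)\varphi_x,\qquad Y=\mathsf SX+\Gamma,\qquad Z=Y+\xi .$$
Here $\Gamma$ and $\xi$ are independent centred Gaussian fields with covariances $\mathsf S$ and $I$.

Let $p_b$ be the law of $Y$ modulo constants in $\sqrt\eta\,\mathbb Z$. Its density is proportional to $e^{-\|\nabla Y\|^2/2-\Phi(Y)}$, where
$$e^{-\Phi(Y)}=\sum_h\exp\Big(-H_N(h)-\tfrac12\|Y\|^2+(Y,X)-\tfrac12(X,\mathsf SX)\Big).\tag{2.2}$$
The sum is over all $h$, including the additive constant. Define
$$U(Y):=\tfrac12\|\nabla Y\|^2+\int_0^1\Phi(Y+\sqrt\eta\,c)\,dc+\text{const},\qquad U(0)=0,$$
and let $\nu_b\propto e^{-U}$. Under $\nu_b$ we again set $Z=Y+\xi$.

**Proposition 2.4.** *The function $U$ is invariant under translations and under the addition of real constants. Its mixed second derivatives are nonpositive, $-\Delta\preceq U''\preceq9I$, and $U\ge0$. Moreover,*
$$\log\int\frac{p_b^2}{\nu_b}+\log\int\frac{\nu_b^2}{p_b}\le Cb^{-1/2}M^2.\tag{2.3}$$

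*Proof.* The last term in (2.2) couples $\varphi_x$ and $\varphi_y$ antiferromagnetically, with strength at most $C\eta b^{-4}e^{-c|x-y|/b}$. For small $c_0$ this is less than $J_{xy}$. The law of $h$ given $Y$ thus satisfies the FKG lattice condition. Hence $\Phi''=I-\operatorname{Cov}[X|Y]$ has nonpositive off-diagonal entries.

Since $\Phi$ is periodic, its average over $c$ is invariant under constants. The Hessian of that average has zero row sums, so it is a Dirichlet form, and it lies between $0$ and $I$. A translation changes $\Phi$ only by a constant shift of its argument, so $U$ is translation invariant. By convexity, $U$ is then minimal at the constants.

For (2.3), write $p^c$ for the law of $Y-\sqrt\eta c$. By regularity and continued fractions, each $c$ admits $z\in\mathbb Z^2$ with
$$|z|\le b^{1/2},\qquad\operatorname{dist}(s_N\cdot z-c,\mathbb Z)\le b^{-1/4}.$$
Couple $h$ with its translate by $z$, and put $\delta_i=b^{-2}\sum_x\psi(x/b-i)(\varphi_{x+z}-\varphi_x)$. Joint convexity of $(p,p')\mapsto p^2/p'$ and a Gaussian computation give
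$$\int p_b^2/p^c\le e^{b^{-1/2}M^2}\,\mathbb Ee^{\|\delta\|^2}.$$

Each $\delta_i$ tests $\varphi$ against a zero-sum function of size $Cb^{-5/2}$ on a box of side $Cb$. Spread this function evenly over the pairs in the box. Then (2.1) yields
$$\log\mathbb Ee^{(\lambda,\delta)}\le C\sum_i\big(b^{-1/2}|\lambda_i|+b^{\varepsilon-1}\lambda_i^2\big).$$
Integrating over Gaussian $\lambda$ shows that $\int p_b^2/p^c\le e^E$, where $E=Cb^{-1/2}M^2$. Replacing $c$ by $-c$ gives the same bound for $\int(p^c)^2/p_b$.

Finally, $\nu_b=\tilde p/m$, where $\tilde p=\exp\int_0^1\log p^c\,dc$ has total mass $m\le1$. Hölder's inequality gives $\int p_b^2/\tilde p\le e^E$ and $\int\tilde p^2/p_b\le e^E$. The first bound implies $m\ge e^{-E}$, and (2.3) follows. ∎

By Talagrand's inequality, the two versions of $Z$ admit a translation-invariant coupling with
$$\mathbb E|\nabla(Z-\tilde Z)(0)|^2\le Cb^{-1/2}.\tag{2.4}$$

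Under $\nu_b$, let $\mathsf C_{xy}=\mathsf C_{xy}(Z):=\operatorname{Cov}[Y_x;Y_y\mid Z]$. Conditional laws are always formed with Lebesgue measure on the additive constant. FKG and shift invariance give
$$\mathsf C_{xy}\ge0,\qquad\sum_y\mathsf C_{xy}=1.$$
The Hamiltonian of $Z$ has Hessian $I-\mathsf C$, and Brascamp–Lieb gives $\mathsf C\preceq\mathsf S$. This Hessian is therefore the Dirichlet form
$$\mathcal E(u)=\tfrac12\sum_{x,y}\mathsf C_{xy}|u_x-u_y|^2,\qquad\tfrac19\|\nabla u\|^2\le\mathcal E(u)\le\|u\|^2.\tag{2.5}$$

### 2.4. Change of scale

A *step* is a pair of scales $(b,b')$ with $K:=b'/b\in[b^{a_3},b^{3a_3}]$. Primes refer to scale $b'$.

Tent functions are refinable. Thus $X'=\mathsf AX$, where $\mathsf A$ is $\sqrt{\eta'/\eta}$ times the tent average at scale $K$. Put $\mathsf B=\mathsf S\mathsf A(1-\Delta)$. For the true height function, $\mathsf BZ-\mathsf SX'$ is Gaussian with covariance $O(K^{-2})$. We may therefore realise
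$$Y'=\mathsf BZ+\Gamma^\sharp,\tag{2.6}$$
with $\Gamma^\sharp$ an independent Gaussian field of covariance at most $I$.

For a vector field $F$ on $\mathbb T_{M'}$, writing coarse gradients as sums of fine ones gives
$$(F,\nabla\mathsf BZ)=\sqrt{\eta'/\eta}\,(\mathsf LF,\nabla Z).$$
Each value of $K\mathsf LF$ is a combination of values of $F$, with coefficients of bounded $\ell^1$ norm. Moreover,
$$\|\mathsf LF-K^{-1}F(\lfloor\cdot/K\rfloor)\|\le C\|\nabla F\|,\qquad\|\nabla\mathsf LF\|\le CK^{-1}\|F\|.\tag{2.7}$$

## 3. Formal statements of the inequality and its ingredients

### 3.1. The resistance

Put $\gamma=b^{-a_1}$ and $R=\lfloor b^{a_2}\rfloor$, and let $B_x=x+[0,R)^2$. Gradient sums over $B_x$ run over the edges contained in $B_x$.

**Definition 3.1 (Resistance).** Let
$$\mathcal N_x(u)=\tfrac12\sum_{y,z\in B_x}\mathsf C_{yz}(u_y-u_z)^2+\gamma\sum_{B_x}|\nabla u|^2 .$$
Define the matrix $0\preceq\mathbf r_x(Z)\preceq\gamma^{-1}I$ by
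$$R^2\,j\cdot\mathbf r_xj=\max_u\Big(2j\cdot\sum_{B_x}\nabla u-\mathcal N_x(u)\Big).$$
Set $\mathcal R(b)=\eta^{-1}\lim_N\nu_b[\mathbf r_0]$, passing to a further subsequence so that all these limits exist.

**Lemma 3.2.** *For every vector field $F$,*
$$\sup_u\big(2(F,\nabla u)-\mathcal E(u)\big)\le(1+10\gamma)\sum_xF_x\cdot\mathbf r_xF_x+C\gamma^{-1}\big(R^2\|\nabla F\|^2+R^{-2}\|F\|^2\big).$$

*Proof.* Apply Definition 3.1 with $j=F_x$, sum over $x$, and divide by $R^2$. This gives
$$2(\tilde F,\nabla u)\le(1+9\gamma)\mathcal E(u)+\sum_x F_x\cdot\mathbf r_xF_x,$$
where $\|\tilde F-F\|\le CR\|\nabla F\|+R^{-1}\|F\|$. Next use $2(F-\tilde F,\nabla u)\le\gamma\mathcal E(u)+9\gamma^{-1}\|F-\tilde F\|^2$, and rescale $u$. ∎

By Brascamp–Lieb, the mean of the right side bounds the variance of $(F,\nabla Z)$. This also holds after any linear tilt of the law of $Z$.

**Lemma 3.3 (Renormalisation inequality).**

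1. *For every step, $\mathcal R(b')\preceq\mathcal R(b)+Cb^{-\varepsilon}(1+|\mathcal R(b)|)I$.*
2. *Suppose that $\mathcal R(b)$ converges to an invertible matrix $\kappa^{-1}$. Then, as $b\to\infty$, uniformly in deterministic $v$,*
$$\nu_b[\mathcal E(v)]\le(1+o(1))\,\eta^{-1}\sum_x\nabla v\cdot\kappa\nabla v+o(1)\|v\|^2 .$$

### 3.2. Ingredients I–III

Fix $g\in C_c^\infty((0,1)^2)$ with $\int g=0$ and $\int g^2=1$. Let $r$ be a power of two with $C\le r\le b^{1/4}$, and tile $\mathbb T_M$ by $n=(M/r)^2$ squares $P$ of side $r$. Rescale each $P$ to the unit square, and let $g_P(i)$ be the integral of $g$ over the cell of $i$. Put $\Xi_P=\eta^{-1/2}(g_P,Z)$.

**Lemma 3.4 (Cost of a profile).**

1. *If $v$ is $2$-Lipschitz on $\mathbb T_M$, then $U(y+v)\le9\|y\|^2+\Lambda M^2$ for all $y$.*
2. *For $\lambda=b^{3\varepsilon}$ and every sign vector $\mathsf e\in\{\pm1\}^n$,*
$$\nu_b\big[\|\Xi-\lambda\mathsf e\|\le\lambda\sqrt n/10\big]\ge e^{-C\lambda^2n}.$$

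Call a random field *tame* if $\|Z_x-Z_y\|_{L^{10}}\le\Lambda|x-y|^{1/10}$ for all $x,y$. By (2.5), $Z$ is tame under $\nu_b$.

**Lemma 3.5 (Stability).** *If two tame fields satisfy $\mathbb E\|\nabla(Z-\tilde Z)\|^2\le\delta M^2$ with $\delta\le1$, then for every $z$,*
$$\sum_x\mathbb E|\mathsf C_{x,x+z}(Z)-\mathsf C_{x,x+z}(\tilde Z)|\le\Lambda\delta^cM^2 .$$

The matrix $\mathbf r_x$ is a $CR^C\gamma^{-2}$-Lipschitz function of the conductances in $B_x$. If $\delta\le b^{-a_3}$, we therefore get
$$\sum_x\mathbb E|\mathbf r_x(Z)-\mathbf r_x(\tilde Z)|\le b^{-ca_3}M^2.\tag{3.1}$$

**Lemma 3.6 (Short range).** *For $1\le\rho\le b^{1/4}$, we have $\sum_{|z|>\rho}\nu_b[\mathsf C_{0z}]\le\Lambda\rho^{-c}$.*

## 4. Convergence of the resistance

**Proposition 4.1.** *The matrices $\mathcal R(b)$ converge to a positive definite matrix, which we call $\kappa^{-1}$.*

*Proof.* Every scale $b''\ge b^{1+a_3}$ is reached from $b$ by a chain of steps, along which $\sum b_i^{-\varepsilon}\le Cb^{-\varepsilon}$. By Lemma 3.3, $\mathcal R$ is bounded and $\mathcal R(b'')\preceq\mathcal R(b)+Cb^{-\varepsilon}I$. Hence $\mathcal R(b)$ converges.

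Suppose that $j\cdot\mathcal R(b)j\to0$ for a unit vector $j$. In Lemma 3.4 take $g=j\cdot\nabla g_0$ with $g_0$ smooth, and take $r\asymp b^{a_3}$. Then $W=\sum_P\Xi_P$ equals $\eta^{-1/2}(F,\nabla Z)$, where on each tile $F=-r^{-1}jg_0+O(r^{-2})$.

Tilt $\nu_b$ by $e^{\tau W}$ with $0\le\tau\le\Lambda$. The relative entropy is at most $\Lambda n$. The tilted mean is $r$-periodic and has Dirichlet energy at most $\Lambda$ per tile, so the tilted field is tame. By Talagrand's inequality, (3.1) applies. Lemma 3.2 then shows that the tilted variance of $W$ is $o(1)n$.

Integrating twice gives $\nu_b[e^{\tau W}]\le e^{o(1)\tau^2n}$. On the other hand, Lemma 3.4 gives $\nu_b[W\ge\lambda n/2]\ge e^{-C\lambda^2n}$. For $\tau=4C\lambda$ these bounds contradict each other. ∎

## 5. The scaling limit (Theorems 1 and 2)

*Proof of Theorem 1.*

**Step 1: upper bound on the variance.** Suppose that $\|F\|\le C$, $\|\nabla F\|\le Cb^{-a_3}$ and $\sum|F|\le b^{5a_3}$. By Lemma 3.2 and (2.4), the true height function satisfies
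$$\eta^{-1}\mathbb E(F,\nabla Z)^2\le\sum_xF_x\cdot\kappa^{-1}F_x+o(1).\tag{5.1}$$

Write a test function as $f=-\operatorname{div}\mathbf F$, with $\mathbf F\in H^1$ compactly supported. Choose $b$ so that $r=L/b\in[b^{a_3},b^{4a_3}]$. Let $F^{(r)}$ record the fluxes of $\mathbf F$ through the sides of a grid of mesh $1/r$.

The difference $\varphi_L(f)-\eta^{-1/2}(F^{(r)},\nabla Z)$ has two parts. One is noise of variance at most $C/(\eta r^2)$. The other tests $\varphi$ against a zero-sum function of $\ell^1$ norm $C/r$, which decays exponentially outside a box of side $CL$. By Lemma 2.1, both tend to zero in $L^2$. Hence
$$\limsup_L\mathbb E\varphi_L(f)^2\le\int\mathbf F\cdot\kappa^{-1}\mathbf F.\tag{5.2}$$

The infimum over $\mathbf F$ is the variance in Theorem 1. By (5.2) and density, it suffices to prove convergence in law for $f=-\operatorname{div}(\kappa\nabla v)$ with $v\in C_c^\infty$. Put $\mathbf F=\kappa\nabla v$ and $\Sigma=\int\nabla v\cdot\kappa\nabla v$.

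**Step 2: choice of scale.** Fix a large number $A$. Choose a step $(b,b')$ such that $r'=L/b'$ satisfies $r'\sqrt{\eta'}\in[A,4A]$, and let
$$W=(\eta')^{-1/2}(F^{(r')},\nabla Z').$$
By (2.6), $W$ equals $\eta^{-1/2}(\mathsf LF^{(r')},\nabla Z)$ plus independent noise of variance at most $C/A^2$. By (2.7), $\|\mathsf LF^{(r')}-F^{(r)}\|\to0$. Thus (5.1) gives
$$\mathbb E(W-\varphi_L(f))^2\le C/A^2+o(1),\qquad\mathbb EW^2\le\Sigma+C/A^2+o(1).$$
By (2.4) at scale $b'$, we may now sample $W$ under $\nu_{b'}$, at the price of an $o(1)$ error in $L^2$.

**Step 3: integration by parts.** Let $S$ be the derivative of the Hamiltonian of $Z'$ in the direction $v'=\sqrt{\eta'}\,v(\cdot/r')$. The derivative of $W$ in this direction is the constant $\Sigma+o(1)$. Integration by parts and Lemma 3.3(2) give
$$\mathbb E[SW]=\Sigma+o(1),\qquad\mathbb ES^2=\mathbb E\,\mathcal E'(v')\le\Sigma+o(1).$$
Hence $\mathbb E(S-W)^2\le C/A^2+o(1)$.

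Integrating by parts once more, we find that for $\tau\in[0,1]$,
$$\big|\mathbb E[We^{i\tau W}]-i\tau\Sigma\,\mathbb Ee^{i\tau W}\big|\le C/A+o(1).$$
Solving this differential inequality gives $|\mathbb Ee^{iW}-e^{-\Sigma/2}|\le C/A+o(1)$. Let $L\to\infty$ and then $A\to\infty$. Since $v$ is arbitrary, this proves convergence in law. The variances converge by (5.2) and Fatou's lemma. ∎

*Proof of Theorem 2.* Let $2D_L$ be the left side of the theorem, and let $\bar\varphi_P$ denote the average of $\varphi$ over a square $P$. Orthogonality and stationarity give
$$D_{2L}-D_L=\tfrac14\sum_P\mathbb E\big(\bar\varphi_P-\bar\varphi_{[0,2L)^2}\big)^2,$$
where $P$ runs over the four quadrants of $[0,2L)^2$. By Theorem 1, the right side tends to its GFF value, $\log2/(2\pi\sqrt{\det\kappa})$. Sum over dyadic scales. ∎

# Part II. Proof of the renormalisation inequality

## 6. Ingredient I: the cost of a profile

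Regularity of $s$ bounds the cost of following a plane. We extend this bound to all Lipschitz profiles.

**Lemma 6.1.** *Fix $\beta,t\in(0,1]$. For large $N$ and every $\beta$-Lipschitz function $v$ on $\mathbb T_N$,*
$$\Pi(v):=-N^{-2}\log\sum_he^{-H_N(h)-\frac t2\|\varphi-v\|^2}\le\sigma(s)+C\beta^2+Ct^{1-2\varepsilon}.$$

*Proof.* Write $\epsilon_*$ for any quantity of the form $C\beta^2+Ct^{1-2\varepsilon}$. Let $H^\circ$ be $H_N$ on $[0,N)^2$ with all pairs that leave this square removed.

Let $\Upsilon\ge0$ be a smooth convex function with $\Upsilon''\le C$ that vanishes on $[-N^{1/4},N^{1/4}]$ and satisfies $\Upsilon(a)\ge a^2-CN^{1/2}$. For a large constant $C_0$ and $a_x=\varphi_x-u_x-c$, set
$$G(u)=-N^{-2}\int_0^1\log\sum_h\exp\Big(-H^\circ(h)-\sum_x\big(ta_x^2+C_0\Upsilon(a_x)\big)\Big)\,dc .$$
As in Proposition 2.4, the Hessian of $G$ is a Dirichlet form.

*Two comparisons.* Let $u$ be periodic and $\beta$-Lipschitz. The removed pairs have energy at most $C_0\sum\Upsilon(a_x)+CN^{3/2}+C\beta^2N^2$. Summing over the additive constant of $h$ also gives $\Pi\ge\sigma(s)-o(1)$. Therefore
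$$G(u)\ge\Pi(u)-\epsilon_*\ge\sigma(s)-\epsilon_*.\tag{6.1}$$

Next, insert the law from Lemma 2.2, with slope $s+\lambda$ and $n\asymp t^{-2}$, into the Gibbs variational principle. This gives
$$G(\lambda\cdot x)\le\sigma_N((s+\lambda)_N)+C|\lambda|^2+\epsilon_*.\tag{6.2}$$

*A wave inequality.* Define
$$\mathsf g(\lambda,\theta)=\tfrac14\sum_{\pm,\pm}G(\pm\lambda\cdot x\pm\theta v)-G(0)\ge0 .$$
Since $(v_x-v_y)^2\le\beta^2|x-y|^2$ and $G''$ is a Dirichlet form,
$$\partial_\theta^2\mathsf g\le\beta^2\Delta_\lambda\mathsf g .$$

Let $\omega$ be the probability density proportional to $\exp(-\sqrt{1+|\lambda|^2/\beta^2})$, so that $\beta^2|\Delta\omega|\le C\omega$. The function $I(\theta)=\int\mathsf g\,\omega\,d\lambda$ then satisfies $I''\le CI$ and $I'(0)=0$. By (6.1), (6.2), dominated convergence and regularity, $I(0)\le\epsilon_*$.

Convexity now gives $\mathsf g(0,1)\le I(1)\le\epsilon_*$. Hence $G(v)+G(-v)\le2\sigma(s)+\epsilon_*$. Applying (6.1) to $v$ and $-v$ finishes the proof. ∎

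*Proof of Lemma 3.4.* For Part 1, let $v$ be $4$-Lipschitz, and let $\hat v$ be the bilinear interpolation of $v/\sqrt\eta$ on $\mathbb T_N$. For $Y=v+\sqrt\eta c$, the quadratic energy in (2.2) is at most
$$\tfrac12\|Y-X\|^2\le\eta b^{-2}\|\varphi-\hat v\|^2+CM^2.$$
Lemma 6.1, with $t=2\eta b^{-2}$ and $\beta=C/(b\sqrt\eta)$, gives $\Phi(Y)\le N^2\sigma(s)+\Lambda M^2$.

For constant $Y$, that energy equals $\frac12(X-Y,\mathsf S(X-Y))$, so $\Phi(Y)\ge N^2\sigma_N(s_N)-C$. Hence $U(v)\le\Lambda M^2$. Part 1 follows from $U(y+v)\le\frac12U(2y)+\frac12U(2v)$ and $U''\preceq9I$.

For Part 2, put $L=rb$. Let $v$ equal $\lambda\mathsf e_P$ times a copy of $g$, dilated by $L$, on each tile. Apply Lemma 6.1 with $\beta=C\lambda/L$ and $t=C_1/L^2$. Since $\lambda^2\gg L^{4\varepsilon}$,
$$\mathbb E\sum_{m\in\mathbb Z}e^{-\frac t2\|\varphi+m-v\|^2}\ge e^{-C_2\lambda^2n},$$
where $C_2$ does not depend on $C_1$. With probability at least $\frac14e^{-C_2\lambda^2n}$, we therefore have
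$$\min_c\|\varphi-v-c\|^2\le4C_2\lambda^2N^2/C_1.$$

For large $C_1$ and $r$, this implies the event in Part 2 with conditional probability at least $1/2$. Finally, (2.3) and Cauchy–Schwarz give $\nu_b[\cdot]\ge p_b[\cdot]^2e^{-Cn}$, because $b^{-1/2}M^2\le n$. ∎

**Corollary 6.2.** *We have $\nu_b[(g_P,Z)^2]\ge1/\Lambda$.*

*Proof.* Let $\varsigma^2=\nu_b[\Xi_P^2]$ and $\theta=10\varsigma/\lambda$. We may assume that $\theta\le1$. The law of $\Xi$ is log-concave, and gives mass at least $3/4$ to the centred ball of radius $2\varsigma\sqrt n$.

Interpolate between this ball and the ball in Lemma 3.4(2). It follows that the ball of radius $0.3\,\theta\lambda\sqrt n$ around $\theta\lambda\mathsf e$ has mass at least $\frac34e^{-C\theta\lambda^2n}$.

There are $e^{cn}$ sign vectors at mutual distance at least $\sqrt n$, and the corresponding balls are disjoint. Hence $\theta\lambda^2\ge c$, that is, $\varsigma\ge c/\lambda$. ∎

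## 7. Ingredient II: stability

For weights $m_x\in[t,2]$ with $t\le1$, and data $\zeta$, let
$$\nu^{\zeta}(dY)\propto\exp\Big(-U(Y)-\tfrac12\sum_xm_x(Y_x-\zeta_x)^2\Big)dY .$$
This law is stochastically increasing in $\zeta$. Strong convexity gives the Wasserstein bound
$$W_2(\nu^\zeta,\nu^{\tilde\zeta})\le2t^{-1}\|\zeta-\tilde\zeta\|.\tag{7.1}$$
Let $\mathsf D(\zeta)$ be the squared $\ell^2$ distance from $\zeta$ to the set of $1$-Lipschitz functions.

**Lemma 7.1.** *If $v$ is $\beta$-Lipschitz with $\beta\le1$, then*
$$W_2(\nu^\zeta+v,\nu^{\zeta+v})^2\le C\beta t^{-2}\big(\Lambda M^2+\mathsf D(\zeta)\big).$$

*Proof.* Let $\zeta_1$ be the closest $1$-Lipschitz function to $\zeta$. The mean of a convex Hamiltonian exceeds its value at any point by at most the dimension. Comparing with $\zeta_1$ and using Lemma 3.4(1), we get
$$\nu^\zeta\big[\|Y-\zeta_1\|^2\big]\le E:=Ct^{-1}\big(\Lambda M^2+\mathsf D(\zeta)\big).$$

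The function $T(v)=\nu^\zeta[U(Y+v)-U(Y)]$ is convex, and Lemma 3.4(1) gives $T(\pm v/\beta)\le CE$. Hence $T(\pm v)\le C\beta E$.

Let $\Psi(\zeta)$ be minus the logarithm of the partition function of $\nu^\zeta$. It is convex by Prékopa's theorem, and Jensen's inequality gives $\Psi(\zeta-v)-\Psi(\zeta)\le T(-v)$. Therefore
$$\mathrm{KL}(\nu^\zeta+v\mid\nu^{\zeta+v})=T(v)+\Psi(\zeta)-\Psi(\zeta+v)\le T(v)+T(-v).$$
Apply Talagrand's inequality. ∎

*Proof of Lemma 3.5.* Let $d=\tilde Z-Z$ and $\beta=\delta^{1/10}$. The function $v_x=\min_y(d_y+\beta|x-y|)$ is $\beta$-Lipschitz, and
$$(d_x-v_x)^2\le\sum_y(d_x-d_y-\beta|x-y|)_+^2 .$$
On average, the terms with $|x-y|\le\beta^{-2}$ contribute at most $C\beta^{-8}\delta$. By tameness, the others contribute at most $\Lambda\beta^2$. Thus $\mathbb E\|d-v\|^2\le\Lambda\beta^2M^2$. The same envelope, applied to $Z$ with slope one, gives $\mathbb E\mathsf D(Z)\le\Lambda M^2$.

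Take $m\equiv1$, so that $\mathsf C(Z)$ is the covariance of $\nu^Z$. Lemma 7.1 and (7.1) give
$$\mathbb EW_2(\nu^Z+v,\nu^{\tilde Z})^2\le\Lambda\beta M^2.$$
All one-site variances are at most one, so Cauchy–Schwarz finishes the proof. ∎

## 8. Ingredient III: short range

Long conductances would allow a distant observer to determine the height of a small box very accurately. We rule this out by showing that fluctuations at intermediate scales remain hidden. Throughout this section we work under $\nu_b$.

Let $\rho$ be a power of two, and tile $\mathbb T_M$ with squares of side $\rho$. Choose a tile uniformly, and a point $o$ uniformly within distance $\rho/8$ of its centre. Declare this tile *hidden*, and hide each other tile independently with probability $1/2$.

Let $O$ be the union of the remaining tiles. The *far data* consist of $o$, $O$ and $Z|_O$.

**Lemma 8.1 (Mixing).** *There is a universal integer $D$ with the following property. Let $r\ge2$, $r'\ge r^D$ and $\rho\ge(r')^D$. Let $Z^\circ=Y+\sqrt{r'}\,\xi^\circ$, with $\xi^\circ$ an independent white noise.*

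*Given $Z^\circ$ and the far data, the law of $\nabla Z$ within distance $10r$ of $o$ is, on average, within total variation distance $\Lambda r^{-10}$ of its unconditional law.*

*Proof.* Put $t=1/r'$. The conditional law of $Y$ is $\nu^\zeta$, with weights $m=t+1_O$ and data $\zeta=(tZ^\circ+1_OZ)/m$. Note that $\mathbb E\mathsf D(\zeta)\le\Lambda M^2/t$.

Resample $Z|_O$ given $Z^\circ$, and call the new data $\zeta^*$. The difference $\zeta^*-\zeta$ is supported on $O$, and its entries are sub-Gaussian with parameter $C/t$. By (7.1), truncating this difference at height $1/t$ has a negligible effect.

Let $v\ge0$ equal $1/t$ on $O$, vanish on the central squares of side $\rho/2$ of the hidden tiles, and be $C/(t\rho)$-Lipschitz. Both $\nu^\zeta$ and $\nu^{\zeta^*}$ lie stochastically between $\nu^{\zeta-v}$ and $\nu^{\zeta+v}$.

By Lemma 7.1, the means of these two extreme laws differ on the central squares by at most $\Lambda t^{-C}\rho^{-1/2}$ per site, on average. Monotone coupling gives the same bound for the $L^1$ transport distance between $\nu^\zeta$ and $\nu^{\zeta^*}$ on those squares. Averaging over $\zeta^*$, we may therefore discard the far data.

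By Brascamp–Lieb, the mutual information between $\nabla Y$ and $\nabla Z^\circ$ is at most
$$\tfrac12\log\det\big(I+t(-\Delta)^{-1}\big)\le C\sqrt t\,M^2,$$
where the determinant is taken on zero-sum functions. By Talagrand's inequality we may also discard $Z^\circ$, at a cost of $Ct^{1/4}$ per gradient.

Adding the noise $\xi$ turns these transport bounds into a total variation bound, with a loss of $r^C$. ∎

*Proof of Lemma 3.6.* Let $r=r_1$ be a large power of two, $r_{i+1}=r_i^D$, and $\rho=r_6\le b^{1/4}$. Let $A$ be a square of side $r$ at $o$. Let $\mathcal G$ be generated by the far data and by the gradients of $Z$ within $A$. Let $y_0$ be a point of $O$ nearest to $o$, and put
$$T=|A|^{-1}\sum_{x\in A}Z_x-Z_{y_0}.$$

**Step 1: $T$ fluctuates given $\mathcal G$.** Let $Z^{(i)}$ be the tent average of $Z$ at scale $r_i$ around $o$. Split $T=T_0+T_1+T_2$, where
$$T_1=Z^{(2)}-Z^{(4)},\qquad T_2=Z^{(4)}-Z_{y_0}.$$
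Let $W=(g_P*\check g_P*Z)(o)$, where $g_P$ is taken at scale $r_3$ and $\check g_P$ is its reflection. All these variables have $L^8$ norm at most $\Lambda$.

The spectral density of $Z$ is at most $C/|k|^2$. Corollary 6.2 therefore gives
$$\mathbb E[T_1W]=\mathbb E(g_P,Z)^2+O(r_2/r_3+r_3/r_4)\ge1/\Lambda-C/r .$$

An average of $Z$ at scale $r'$ or larger agrees with the same average of $Z^\circ$, up to $C/\sqrt{r'}$ in $L^2$. Lemma 8.1 thus makes gradient variables of range $r_i$ almost independent of the far data and of all averages at scales $r_{i+1}$ and above.

Apply this from fine to coarse. In each line below, the listed groups are almost independent:

- $(\nabla Z|_A,T_0)$; $W$; the far data.
- $\nabla Z|_A$; $(T_1,W)$; the far data.
- $\nabla Z|_A$; $W$; the far data together with $T_2$.

Up to errors of $\Lambda/r$ in $L^1$, it follows that
$$\mathbb E[W|\mathcal G]=0,\qquad\mathbb E[W^2|\mathcal G]=\mathbb EW^2,\qquad\mathbb E[TW|\mathcal G]=\mathbb E[T_1W].$$
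By Cauchy–Schwarz, $\operatorname{Var}[T|\mathcal G]\ge1/\Lambda$ outside an event of probability $\Lambda/r$.

**Step 2: Fisher information.** Given $\mathcal G$, the density $\varrho$ of $T$ is log-concave. It is also a convolution with a Gaussian of variance $r^{-2}$. Its score $S=-\varrho'/\varrho$ therefore satisfies
$$\mathbb E[S^4|\mathcal G]\le3r^4,\qquad\mathbb E\big[|S|\,\big|\,\mathcal G\big]=2\max\varrho\le C\operatorname{Var}[T|\mathcal G]^{-1/2}.$$
Hölder's inequality and Step 1 give $\mathbb ES^2\le\Lambda r^{4/3}$.

**Step 3: conductances.** Let $\mathsf C^*$ be the covariance of $Y$ given $Z|_{A\cup O}$. Shift invariance gives $\sum_{y\in A\cup O}\mathsf C^*_{xy}=1$. Differentiating the density of $Z|_{A\cup O}$ twice in the direction $1_A$, we obtain
$$\mathbb ES^2=|A|-\sum_{x,y\in A}\mathbb E\mathsf C^*_{xy}=\mathbb E\sum_{x\in A,\,y\in O}\mathsf C^*_{xy}.$$

The means $\mathbb E[Y_x|Z]$ are increasing in $Z$, and $Z$ satisfies the FKG lattice condition. The law of total covariance thus gives $\mathsf C^*_{xy}\ge\mathbb E[\mathsf C_{xy}\mid Z|_{A\cup O}]$.

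Any point at distance more than $2\rho$ from $A$ lies in $O$ with probability $1/2$. Hence
$$\sum_{|z|>4\rho}\mathbb E\mathsf C_{0z}\le\Lambda r^{-2/3}.$$
Since $\rho$ is a fixed power of $r$, the lemma follows. ∎

## 9. Proof of Lemma 3.3

Fix a step $(b,b')$. For a large constant $C_1$, set
$$\mathsf R=\eta'\big(\mathcal R(b)+C_1b^{-\varepsilon}(1+|\mathcal R(b)|)I\big),\qquad\mathsf n=C_1(1+|\mathcal R(b)|)\,|\mathsf R|^2|\mathsf R^{-1}|^2 .$$
Then $|\mathsf R^{-1}|\le\Lambda$ and $\mathsf n\le\gamma^{-2}$. On $\mathbb T_{M'}$ define the Fourier multipliers
$$\mathsf a=\nabla^*\mathsf R^{-1}\nabla,\qquad q=\frac{\mathsf a}{1+\mathsf n\mathsf a}.$$

**Step 1: a lower bound on the new conductances.** Let
$$\mathsf d_x=\sup_w\big((w,qw)-\mathcal E'(w)\big),$$
where the supremum is over complex $w$ with $|w|\le1_{B'_x}$. We claim that
$$\nu_{b'}[\mathsf d_0]\le b^{-ca_3}.\tag{9.1}$$

Sample $Z$ under $\nu_b$, and define $Y^\sharp$ by the right side of (2.6). Let $\nu^\sharp$ be its law, which is log-concave. Define $Z^\sharp$, $\mathsf C^\sharp$ and $\mathcal E^\sharp$ from $Y^\sharp$ as in Section 2.3. The entropy inequality, data processing and (2.3) give
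$$\mathrm{KL}(\nu^\sharp|\nu_{b'})\le2\,\mathrm{KL}(\nu_b|p_b)+\log\int p_{b'}^2/\nu_{b'}\le CK^2b^{-1/2}(M')^2 .$$

By the chain rule, this also bounds the mean relative entropy between the two conditional laws given the noisy field. By Talagrand's inequality, the entries of $\mathsf C^\sharp(Z^\sharp)$ and $\mathsf C'(Z^\sharp)$ are therefore $b^{-c}$-close in mean.

The field $Z^\sharp$ is tame. By Talagrand's inequality and Lemma 3.5, we may also replace $\mathsf C'(Z^\sharp)$ by $\mathsf C'(Z')$, with $Z'$ sampled under $\nu_{b'}$. It thus suffices to prove (9.1) for $\mathcal E^\sharp$.

Let $w$ be a maximiser, and treat its real and imaginary parts separately. Put
$$f=qw,\qquad F=\mathsf R^{-1}\nabla(1+\mathsf n\mathsf a)^{-1}w,$$
so that $f=\nabla^*F$. The noise in $Z^\sharp-\mathsf BZ$ has covariance at most $2I$. The marginal inequality of Section 2.1 therefore gives
$$\mathcal E^\sharp(w)\ge2(f,w)-2\|f\|^2-\frac{\eta'}{\eta}\,\mathbb E\Big[\sup_u\big(2(\mathsf LF,\nabla u)-\mathcal E(u)\big)\,\Big|\,Z^\sharp\Big].\tag{9.2}$$

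We bound the supremum by Lemma 3.2. The covariance of $\mathsf BZ$ is at most $C(-\Delta)^{-1}$. The mutual information between $\nabla Z$ and $\nabla Z^\sharp$ is thus at most $C(M')^2=CK^{-2}M^2$. By Talagrand's inequality, $Z$ can be coupled closely to a copy that is independent of $Z^\sharp$. Then (3.1) gives
$$\sum_i\mathbb E\big|\mathbb E[\mathbf r_i|Z^\sharp]-\eta\mathcal R(b)\big|\le b^{-ca_3}M^2 .$$

Summed over all box positions $x$, the values $|\mathsf LF(i)|^2$ total at most $\Lambda(R')^4K^{-2}$ at each site $i$. We may therefore replace $\mathbf r_i$ by $\eta\mathcal R(b)$, at a mean cost of $b^{-ca_3}$ per box.

After this replacement, use (2.7) and $2\|F\|\|\nabla F\|\le\eta'\|F\|^2+\|\nabla F\|^2/\eta'$. The last two terms of (9.2) then have total size at most
$$2\|f\|^2+(F,\mathsf RF)+C|\mathcal R(b)|\,\|\nabla F\|^2\le(f,(\mathsf a^{-1}+\mathsf n)f)=(w,qw).$$
This proves (9.1).

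**Step 2: folding.** Fix a unit vector $j$, write $B=B'_0$, and let $u$ attain the maximum defining $j\cdot\mathbf r'_0j$. Put
$$\theta=\gamma^4,\qquad w=1_Be^{i\theta u}.$$
The conductances are nonnegative, so
$$\mathcal E'(w)\le\mathsf l+\tfrac12\theta^2\sum_{x,y\in B}\mathsf C'_{xy}(u_x-u_y)^2,\qquad\mathsf l=\sum_{x\in B,\,y\notin B}\mathsf C'_{xy}.$$
Lemma 3.6 gives $\mathbb E\mathsf l\le\Lambda(R')^{-c}|B|$.

Consider the symbol
$$\tilde q(k)=q(k)-2\theta\,j\cdot\sin k+(1+\gamma)\theta^2\,j\cdot\mathsf Rj .$$
It is nonnegative, for the following reasons.

- Where $\mathsf n\mathsf a\le\gamma$, we have $q\ge(\sin k\cdot\mathsf R^{-1}\sin k)/(1+\gamma)$, and we complete the square.
- Elsewhere, $q\ge\gamma/(2\mathsf n)\gg\theta$.

For each direction $e$, we have $(w,\sin(k\cdot e)\,w)=\sum_B\sin(\theta\nabla_eu)$. Use $|\sin a-a|\le a^2$, and absorb the error into the gradient term of $\mathcal N_0'$, which is possible since $2\theta\le\gamma'$. We obtain
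$$|B|\,j\cdot\mathbf r'_0j+\theta^{-2}(w,\tilde qw)\le(1+\gamma)|B|\,j\cdot\mathsf Rj+\theta^{-2}(\mathsf l+\mathsf d_0).\tag{9.3}$$

The last term has mean at most $\gamma|B|$. Taking expectations and dividing by $\eta'|B|$ proves Part 1.

**Step 3: the case of equality.** Assume now that $\mathcal R(b)\to\kappa^{-1}$. Then $\mathsf n$ is bounded. Both $\mathsf R$ and $\mathbb E\mathbf r_0'$ equal $\eta'(\kappa^{-1}+o(1))$.

Let $\ell=(\eta')^{-1/2}$, and define the small vector $k_0$ by $\sin k_0=(1+\gamma)\theta\mathsf Rj$. The two cases in Step 2, together with (9.3), give
$$\tilde q(k)\ge c\min(\ell^2|k-k_0|^2,1),\qquad\mathbb E(w,\tilde qw)=o(\ell^2|k_0|^2|B|).$$

A Fourier cutoff therefore splits $\tilde w_x=e^{-ik_0\cdot x}w_x$ as $w_1+w_2$, with
$$\mathbb E\big[\|\nabla w_1\|^2+\ell^{-2}\|w_2\|^2\big]=o(|k_0|^2|B|).$$
Recall the pointwise bound $|w_1(x)-w_1(y)|\le C|x-y|(\mathsf M(x)+\mathsf M(y))$, where $\mathsf M$ is the Hardy–Littlewood maximal function of $|\nabla w_1|$. By the maximal inequality, there is a random bad set of expected size $o(|B|)$ outside which
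$$|\tilde w_x-\tilde w_y|\le o(|k_0|)\,(|x-y|+\ell).$$

Call $x,y\in B$ a *good pair* if neither point is bad and $|x-y|\le1/\gamma$. For such a pair,
$$\theta|u_x-u_y|\ge|w_x-w_y|\ge|k_0\cdot(x-y)|-o(|k_0|)\,(|x-y|+\ell).\tag{9.4}$$

Take the union of the bad sets over a finite family of directions $j$, and let this family become dense sufficiently slowly. Define
$$\mathbf a=\frac{\eta'}{2|B|}\,\mathbb E\sum_{x,y\text{ good}}\mathsf C'_{xy}\,(x-y)\otimes(x-y).$$
The maximiser satisfies $\mathcal N'_0(u)=|B|\,j\cdot\mathbf r'_0j$. Thus (9.4) gives, for $e=\kappa^{-1}j$,
$$e\cdot\mathbf ae\le e\cdot\kappa e+o(1)(1+\operatorname{tr}\mathbf a).$$
Hence $\mathbf a\preceq\kappa+o(1)$.

The pairs that meet $B$ and are not good have total expected conductance $o(|B|)$. This follows from $\sum_y\mathsf C'_{xy}=1$ and Lemma 3.6. Uniformly in $k$, we conclude that
$$\sum_z\nu_{b'}[\mathsf C'_{0z}]\,(1-\cos k\cdot z)\le(1+o(1))\,\frac{k\cdot\kappa k}{\eta'}+o(1).$$
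The left side is the symbol of the mean of $\mathcal E'$, and is at most one. Part 2 follows. ∎
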